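\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\title{\bf Quasiconformal mappings with prescribed Jacobian and their optimal distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newtheorem*{ML}{Main Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\maketitle

\begin{abstract}
We determine how large the bilipschitz constant of a planar mapping with prescribed Jacobian has to be. For densities with values in $[1,2]$ and Lipschitz constant $N$, the answer in the worst case is $(\log N)^{3/4}$, up to powers of $\log\log N$. The key fact is that the level curves of one coordinate can be bent so that the density has small discrepancy along all of them at once.

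We also show that every measurable density bounded above and below is the Jacobian of a homeomorphism which is bilipschitz up to a fixed power of the logarithm. Finally, the modulus of continuity $\log^{-\alpha}(1/r)$ of the density guarantees a bilipschitz solution exactly when $\alpha>1$.
\end{abstract}

\section{Introduction}
Let $\Phi$ be a quasiconformal mapping of the plane. Up to a rotation of the image, its differential is determined by the Beltrami coefficient $\mu=\overline\partial\Phi/\partial\Phi$ and the Jacobian $J\Phi$. The mapping is bilipschitz precisely when $J\Phi$ is bounded above and away from zero. Mateu, Orobitg and Verdera \cite{MOV} prescribe $\mu$ and ask when this happens. They extend Schauder's theorem to coefficients that are H\"older on finitely many $C^{1+\ep}$ domains, with no restriction on the H\"older norm (see also \cite{GR}). Here we prescribe the other quantity, that is, we study the equation
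\begin{equation}\label{jac}
J\Phi=|\partial\Phi|^2-|\overline\partial\Phi|^2=\rho
\end{equation}
on the square $Q=[0,1]^2$, with $\rho$ bounded above and away from zero.

Equation \eqref{jac} has its own Schauder theory: a H\"older density is the Jacobian of a $C^{1+\ep}$ diffeomorphism \cite{DM}. Burago and Kleiner \cite{BK1} and McMullen \cite{Mc} discovered that a continuous density need not be the Jacobian of a bilipschitz mapping. They deduced that there are separated nets which are not bilipschitz equivalent to $\Z^2$.

It has remained unclear by how much the bilipschitz property can fail. For bounded measurable $\rho$, Rivi\`ere and Ye \cite{RY} and McMullen obtain a H\"older solution, with an exponent depending on the bounds of $\rho$. In the other direction, Dymond and Kalu\v za \cite{DK} rule out the modulus of continuity $r\log^\alpha(1/r)$ for a small $\alpha>0$. For a density with Lipschitz constant $N$, these methods place the best bilipschitz constant between a small power of $\log N$ and a power of $N$. We know of no better published bounds. Our main result identifies the exponent.

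\begin{theorem}\label{T1}
There is an absolute constant $C$ such that the following holds for all $N\ge100$.

(a) Each $\rho:Q\to[1,2]$ with $\Lip\rho\le N$ is, on $Q$, the Jacobian of a homeomorphism of the plane with bilipschitz constant at most
$$C\,(\log N)^{3/4}(\log\log N)^4 .$$

(b) There is $\rho:Q\to[1,2]$ with $\Lip\rho\le N$ such that each Lipschitz mapping $\Phi:Q\to\R^2$ with $J\Phi=\rho$ a.e.\ satisfies
$$\Lip\Phi\ge C^{-1}(\log N)^{3/4}(\log\log N)^{-2}.$$
\end{theorem}

When $1\le J\Phi\le2$, the dilatation of $\Phi$ is comparable to $|D\Phi|^2$. This gives the following.

\begin{corollary}
The infimum of the $K$ such that each $\rho:Q\to[1,2]$ with $\Lip\rho\le N$ is, on $Q$, the Jacobian of a $K$-quasiconformal mapping is $(\log N)^{3/2+o(1)}$.
\end{corollary}

The situation is thus very different from that of the Beltrami equation. There, truncated radial stretchings show that the bilipschitz constant may be as large as a power of $\Lip\mu$.

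For densities with no regularity at all, the H\"older loss of \cite{RY,Mc} becomes a fixed power of the logarithm.

\begin{theorem}\label{T2}
(a) Let $\rho$ be measurable on $Q$, with $A^{-1}\le\rho\le A$. There is a homeomorphism $\Phi$ of $Q$ into the plane such that $|\Phi(E)|=\int_E\rho$ for all Borel sets $E\subset Q$ and
$$
C(A)^{-1}\log^{-6}\frac3{|x-y|}\le\frac{|\Phi(x)-\Phi(y)|}{|x-y|}\le C(A)\log^6\frac3{|x-y|},\qquad x\ne y.
$$

(b) There is a measurable $\rho:Q\to[1,2]$ for which no homeomorphism with $|\Phi(E)|=\int_E\rho$ has modulus of continuity $O(r\log^\beta(1/r))$ with $\beta<3/4$.
\end{theorem}

We can also locate the point at which the Schauder theory of \eqref{jac} breaks down.

\begin{theorem}\label{T3}
If $\alpha>1$, each $\rho:Q\to[1,2]$ with modulus of continuity $O(\log^{-\alpha}(1/r))$ is the Jacobian of a bilipschitz mapping. There is $\rho:Q\to[1,2]$ with modulus of continuity $O(\log^{-1}(1/r))$ which is not the Jacobian of any Lipschitz mapping.
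\end{theorem}

Only the second assertion is new. The sufficiency of a Dini type condition is well known (compare \cite{RY,BK2}).

Section 2 sketches the argument and explains the number $3/4$. The Main Lemma is proved in Section 3. In Section 4 we use it to change the Jacobian of a mapping on a disc, and in Section 5 we complete the proof of Theorem \ref{T1}(a). Section 6 deals with measurable densities. Sections 7 and 8 contain the negative results.

Several ingredients are borrowed. The Main Lemma rests on Banaszczyk's vector balancing theorem \cite{Ba}, applied one binary digit at a time as in \cite{LSV}. Lemma \ref{dini} is Moser's flow argument \cite{Mo}. Placing patterns along nested segments in order to increase the stretching is the method of \cite{BK1,Mc}. The pattern we use, and its estimate, are different from theirs. Other non-existence results for \eqref{jac} are in \cite{DKK,Ta}. For densities that change sign, Suragan \cite{Su} has recently shown that even the expected Sobolev solutions may fail to exist.

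\section{Sketch of the proof}
Think of $\rho$ as made of about $k=\log N$ dyadic layers of oscillation. The classical constructions add the layers one by one, and each layer multiplies the Lipschitz constant by a fixed factor. We start instead from the linear mapping $\operatorname{diag}(\Lambda,1/\Lambda)$, with $\Lambda$ large, and add each layer at the price of a factor close to $1+1/k$.

Write $\Phi=(\Lambda s,V/\Lambda)$ and take $s$ and $t=x_2$ as coordinates. Then \eqref{jac} says that $\partial_tV$ is the density, expressed in the new coordinates. So $V$ is obtained by integrating along the level curves of $s$, and the problem is to keep $\partial_sV$ small. In other words, neighbouring curves must collect nearly the same mass. We achieve this by bending the curves.

Three operations have the same effect on the norm of $D\Phi$, namely a factor $1+O(\eta)$:
\begin{itemize}
\item changing the spacing of the curves by a factor $1+\eta$;
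\item tilting the curves by $\sqrt\eta$;
\item adding to $\partial_sV$ a term of size $\Lambda^2\sqrt\eta$.
\end{itemize}
The last two are cheap because, to first order, they are rotations of the domain and of the image.

Take the wavelength of the layer as unit of length. The restriction on the spacing makes the curves move in bundles of width $1/\eta$. The restriction on the tilt means that a bundle needs a length $\eta^{-1/2}$ to move by one unit. On each stretch of that length we choose a position for the bundle, and we have to balance $1/\eta$ running sums whose increments have size $\eta^{-1/2}$. The Main Lemma does this with an error $\eta^{-1/2}\cdot\eta^{-1/2}$, up to logarithms. We therefore need $1/\eta\le\Lambda^2\sqrt\eta$, and $\eta=1/k$ gives $\Lambda=k^{3/4}$.

The rotations accumulate. Hence the axes must be chosen anew after every $O(\log k)$ layers, and differently in different places. This is the reason for the local statement in Section 4.

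For the lower bound we need a density whose discrepancy cannot be made smaller. We use the chirp $\cos(xt/T)$, whose rows are orthogonal, like those of a Hadamard matrix.

Throughout, $C$ and $c$ are positive constants, absolute unless stated otherwise, and $D(x,r)$ is a disc. We fix a smooth radial probability density $\varphi$ supported in the unit disc and set $\varphi_r(x)=r^{-2}\varphi(x/r)$.

\section{The Main Lemma}
In this section the points of the plane are written $(s,t)$. Let $\xi_1,\dots,\xi_6$ be independent and uniformly distributed on $[0,1]$, and let $\kappa$ be the density of $\frac16\sum_i\sin2\pi\xi_i$. It is supported in $[-1,1]$. Its Fourier transform is the sixth power of a Bessel function, hence $O(|y|^{-3})$. Thus $\kappa,\kappa',\kappa''$ are in $L^2$, and so in $L^1$. Set $\kappa_w(s)=w^{-1}\kappa(s/w)$. Convolution with $\kappa_w$ always acts on the variable $s$.

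Given $w>0$ and $\chi:\R^2\to[0,1]$, define the averaging operator
\begin{equation}\label{P}
Ph(s,t)=\int h\big(s+w\chi(s,t)g,\,t\big)\,\kappa(g)\,dg .
\end{equation}

\begin{ML}
Let $0<\eta\le\delta\le1$, $w>0$ and $Y\ge2/\eta$. Let $\chi:\R^2\to[0,1]$ be smooth, supported in a square of side $Yw$, with $|\nabla^i\chi|\le(\eta/w)^i$ for $i=1,2$. Let $M$ be measurable and $A$-Lipschitz in $s$. Then there is a smooth function $Z$ such that
\begin{equation}\label{Z}
|Z|\le w\chi,\quad|\partial_sZ|\le C\eta,\quad|\partial_tZ|\le C\delta,\quad|\partial_s^2Z|\le\frac{C\eta^2}w,\quad|\nabla^2Z|\le\frac Cw,
\end{equation}
and, for all $s$ and $t$,
\begin{equation}\label{bal}
\Big|\int_{-\infty}^t\big[M(s+Z(s,\tau),\tau)-PM(s,\tau)\big]\,d\tau\Big|\le CA\,w^2\,\frac{\log^3Y}{\delta\sqrt\eta}.
\end{equation}
\end{ML}

We use the following theorem of Banaszczyk \cite{Ba}. \emph{Let $\mathcal K$ be a convex body of standard Gaussian measure at least $1/2$ in a finite dimensional Euclidean space, and let $v_1,\dots,v_n$ be vectors of norm at most $1/5$. Then there are signs $\ep_i$ with $\sum\ep_iv_i\in\mathcal K$.}

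\begin{lemma}\label{prefix}
Let $Y\ge2$ and $n\le3Y$. Let $v_1,\dots,v_n$ be in the unit ball of the Sobolev space $H^1(\R)$, all supported in one interval of length $Y$. Then there are signs such that $\|\sum_{i\le m}\ep_iv_i\|_\infty\le C\log^2Y$ for all $m\le n$.
\end{lemma}

\begin{proof}
Take $p\le C\log Y$ with $n\le2^p$. Form the orthogonal sum of copies of the span of the $v_i$, one copy for each dyadic block $I\subset\{1,\dots,2^p\}$. Let $\tilde v_i$ have component $v_i$ if $i\in I$, and $0$ otherwise. Then $|\tilde v_i|\le\sqrt{p+1}$.

Let $\mathcal N$ be a net of mesh $n^{-2}$ in the interval. The functionals $x\mapsto x_I(s)$, $s\in\mathcal N$, have norm at most $1$, and there are at most $Y^C$ of them. So the set where all of them are bounded by $C\sqrt{\log Y}$ has Gaussian measure at least $3/4$. Intersect it with a large ball and apply Banaszczyk's theorem. We get signs with $|\sum_{i\in I}\ep_iv_i(s)|\le C\log Y$ for all $I$ and all $s\in\mathcal N$. Finally, $\{1,\dots,m\}$ is a disjoint union of at most $p+1$ blocks, and $|v_i(s)-v_i(s')|\le|s-s'|^{1/2}$.
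\end{proof}

\begin{proof}[Proof of the Main Lemma]
By scaling we may assume $w=A=1$. Fix $\phi\in C_c^\infty((-1,1)^2)$ with $0\le\phi\le1$ and $\phi=1$ on $[-\frac12,\frac12]^2$. For $a\in\Z^2$ set $\phi_a(s,t)=\phi(\eta s-a_1,\delta t-a_2)$. Given numbers $\xi_{a,i}\in[0,1]$, define
$$
Z=\frac\chi6\sum_{i=1}^6\sin\Big(2\pi\sum_a\phi_a\,\xi_{a,i}\Big).
$$
Then \eqref{Z} holds for every choice of these numbers.

Suppose that the $\xi_{a,i}$ are independent and uniform on $[0,1]$. At each point some $\phi_a$ equals $1$, so the six inner sums are independent and uniform modulo $1$. Hence the expectation of $M(s+Z,t)$ is $PM(s,t)$. Now keep only the first $q=\lceil\log_2Y\rceil$ binary digits of each $\xi_{a,i}$. The expectation changes by at most $C/Y$, and only on the support of $\chi$. This contributes at most $C$ to \eqref{bal}.

We fix the digits in $24q$ rounds. A round is labelled by a class in $(\Z/2\Z)^2$, an index $i$ and a binary place. In that round we fix that digit of $\xi_{a,i}$ for all $a$ in the class. Encode these digits by signs $\ep_a$. The functions $\phi_a$ of one class have disjoint supports. Therefore the conditional expectation of $M(s+Z,t)$, given the digits fixed so far, changes during the round by
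$$
\sum_a\ep_aD_a(s,t).
$$
Here $D_a$ is half the difference between the conditional expectations corresponding to $\ep_a=1$ and $\ep_a=-1$, and it depends only on the earlier rounds. It vanishes where $\chi\phi_a$ does, and $|D_a|+|\partial_sD_a|\le C$. Thus $v_a=\int D_a(\cdot,t)\,dt$ satisfies $\|v_a\|_{H^1}\le C/(\delta\sqrt\eta)$.

For each $a_1$, order the nonzero $v_a$ according to $a_2$ and choose their signs by Lemma \ref{prefix}. For a given $(s,t)$, only one value of $a_1$ contributes to $\int_{-\infty}^t\sum\ep_aD_a$. This integral is a partial sum of the $\ep_av_a(s)$, plus at most one incomplete term of size $C/\delta$. So it is bounded by $C\log^2Y/(\delta\sqrt\eta)$. Adding over the rounds gives \eqref{bal}.
\end{proof}

\section{Changing the Jacobian on a disc}
In this section and the next, $k$ is a sufficiently large number and
$$
\ell=\log k,\quad\theta=k^{-1/2},\quad\Theta=\theta\ell^{1/4},\quad\delta=\theta\ell^{-2},\quad\eta=\theta^2\ell^{-2},\quad\Lambda=k^{3/4}\ell^4 .
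$$
We write $|F|$ for the Hilbert--Schmidt norm of a matrix. On nonzero matrices we use the distance
$$
\Delta(F,G)=\Big|\frac F{|F|}-\frac G{|G|}\Big|+\frac1\Theta\Big|\log\frac{|F|}{|G|}\Big| ,
$$
and we set $\Omega_\Phi(h)=\sup_{|x-y|\le h}\Delta(D\Phi(x),D\Phi(y))$. Clearly $\Omega_\Phi(mh)\le m\,\Omega_\Phi(h)$ for positive integers $m$.

\begin{lemma}\label{disc}
Let $w>0$, $R=k^{12}w$ and $k^{-4000}w\le r\le w$. Let $\Phi:\R^2\to\R^2$ be of class $C^1$, with
$$
\Lambda/2\le|D\Phi|\le2\Lambda,\quad|J\Phi|\le3,\quad\Omega_\Phi(10R)\le\Theta,\quad\Lip D\Phi\le1/r .
$$
Let $E$ be a smooth vector field supported in $D(x_0,R)$, with $|E|\le w$. Assume that $f=\dv E$ satisfies $|f|\le3$ and $\Lip f\le1/r$. Then there is a $C^1$ mapping $\widetilde\Phi$, equal to $\Phi$ off $D(x_0,5R)$, such that
\begin{itemize}
\item[(a)] $|J\widetilde\Phi-J\Phi-f|\le C\eta^2$;
\item[(b)] $\big|\log|D\widetilde\Phi|-\log|D\Phi|\big|\le C\Theta^2$;
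\item[(c)] $\Omega_{\widetilde\Phi}(h)\le C\,\Omega_\Phi(h)+C\theta$ for $0<h\le R$;
\item[(d)] $\Lip D\widetilde\Phi\le k^{10}/r$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: coordinates.} After rigid motions of the domain and of the image, $x_0=\Phi(x_0)=0$ and $D\Phi(0)$ is diagonal, with first entry $\lambda\simeq\Lambda$ and second entry $O(1/\Lambda)$. On $D(0,10R)$ write
$$
D\Phi=\lambda\begin{pmatrix}1+\alpha&\beta\\ \gamma&\nu\end{pmatrix}.
$$
The bound on $\Omega_\Phi$ shows that $\alpha,\beta,\gamma,\nu$ are $O(\Theta)$. The bound on $J\Phi$ then gives $\nu=O(\Theta^2)$. Since $|D\Phi|=\lambda(1+O(\Theta^2))$, we also get $\alpha=O(\Theta^2)$.

Any matrix $F$ of this form, with entries of these sizes, satisfies
$$
\log|F|=\log\lambda+\alpha+\tfrac12(\beta^2+\gamma^2)+O(\Theta^4),\qquad\frac F{|F|}=\begin{pmatrix}1&\beta\\ \gamma&0\end{pmatrix}+O(\Theta^2).
$$
Hence, for two such matrices, each of the quantities
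\begin{equation}\label{comp}
\Delta(F,F')\qquad\text{and}\qquad\Theta^{-1}|\alpha-\alpha'|+|\beta-\beta'|+|\gamma-\gamma'|
\end{equation}
is at most $C$ times the other plus $C\theta$.

Set $\Xi(x)=(\Phi^1(x)/\lambda,\,x_2)=(s,t)$. Since $|D\Xi-I|\le C\Theta$, this is a diffeomorphism of $D(0,10R)$ onto a set containing $D(0,9R)$. Put $V_0=\lambda\Phi^2\circ\Xi^{-1}$. Then
$$
\partial_tV_0\circ\Xi=\frac{J\Phi}{1+\alpha},\qquad\partial_sV_0\circ\Xi=\frac{\lambda^2\gamma}{1+\alpha}.
$$
Define
$$
F_0=\frac f{1+\alpha}\circ\Xi^{-1},\qquad\sigma_0=\partial_tV_0+F_0 .
$$
By Piola's identity, $F_0=\dv\widehat E$ with $|\widehat E|\le2w$ and $\widehat E$ supported in $Q_0=[-2R,2R]^2$. Moreover $|\sigma_0|\le7$, and $\sigma_0$ and $\nabla V_0$ have Lipschitz constant at most $C\Lambda/r\le k/r$.

\medskip
\emph{Step 2: bending the level curves.} Let $w_l=2^{1-l}k^6w$, and let $n$ be the first index with $w_n\le k^{-4}r$. Then $n\le C\ell$. For $1\le l\le n$ let $Q_l=[-(2+l/k)R,(2+l/k)R]^2$. Choose a smooth $\chi_l:\R^2\to[0,1]$, supported in $Q_l$, equal to $1$ on the $R/(2k)$-neighbourhood of $Q_{l-1}$, with $|\nabla^i\chi_l|\le C(k/R)^i$ for $i=1,2$. Let $P_l$ be the operator \eqref{P} associated with $w_l$ and $\chi_l$. Since $w_l|\nabla\chi_l|\le Ck^{-5}$, we have
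\begin{equation}\label{comm}
|\partial P_lh-P_l\partial h|\le Ck^{-5}\|\partial_sh\|_\infty,\qquad\partial=\partial_s\text{ or }\partial_t .
\end{equation}

For $l=1,\dots,n-1$ we proceed as follows. Let $M_{l-1}$ be the primitive of $\sigma_{l-1}$ in $s$ that vanishes at $s=0$. Apply the Main Lemma to it, with $w_l$, $\chi_l$ and $Y=6R/w_l\le k^C$. Only the values of $M_{l-1}$ near $Q_l$ matter. Call $Z_l$ the resulting function and set
\begin{gather*}
\Psi_l=(s+Z_l,t),\qquad\sigma_l=(\sigma_{l-1}\circ\Psi_l)(1+\partial_sZ_l),\\
A_l=M_{l-1}\circ\Psi_l-P_lM_{l-1},\qquad F_l=\partial_sA_l .
\end{gather*}
Then $|\sigma_l|\le7(1+C\eta)^l\le8$, and $A_l$ is supported in $Q_l$. By \eqref{bal} and \eqref{comm},
\begin{equation}\label{level}
\Big|\int_{-\infty}^tA_l\Big|\le CSw_l^2,\qquad\sigma_l=P_l\sigma_{l-1}+F_l+O(k^{-5}),
\end{equation}
where $S=\theta^{-2}\ell^6$. The parameters have been chosen so that
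\begin{equation}\label{par}
n\delta\le\theta,\qquad n\eta\le\theta^2,\qquad nS\le\theta\Lambda^2,\qquad nk^{-3}\le\eta^2 .
\end{equation}

Write $\Psi=\Psi_1\circ\dots\circ\Psi_{n-1}=(X,t)$. The chain rule, \eqref{Z} and \eqref{par} give
\begin{equation}\label{X}
|\partial_sX-1|\le C\theta^2,\quad|\partial_tX|\le C\theta,\quad|\partial_s^2X|\le C\eta^2/w_n,\quad|\nabla^2X|\le C/w_n .
\end{equation}
Consequently $\sigma:=\sigma_{n-1}=(\sigma_0\circ\Psi)\,\partial_sX$ satisfies
\begin{equation}\label{sig}
|\partial_s\sigma|\le C\eta^2/w_n,\qquad|\nabla\sigma|\le C/w_n .
\end{equation}

\medskip
\emph{Step 3: the second coordinate.} For $1\le l\le n$ we have $P_lF_{l-1}=\kappa_{w_l}*F_{l-1}$, because $\chi_l=1$ near the support of $F_{l-1}$. Set $H_l=\int_{-\infty}^t\kappa_{w_l}*F_{l-1}$. We claim that
$$
|H_l|\le CSw_l,\qquad|\partial_sH_l|\le CS .
$$
For $l\ge2$ this follows from \eqref{level}, since $H_l=\kappa_{w_l}'*\int_{-\infty}^tA_{l-1}$. For $l=1$ it follows from
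$$
H_1=\kappa_{w_1}*\widehat E_2+\int_{-\infty}^t\kappa_{w_1}'*\widehat E_1\qquad\text{and}\qquad wR=w_1^2 .
$$

Define $V_l=P_lV_{l-1}+\chi_lH_l$. By \eqref{comm} and induction, $|\partial_sV_l|\le C\Theta\Lambda^2+ClS\le k^2$ and
$$
\partial_sV_l=P_l\,\partial_sV_{l-1}+O(S),\qquad\partial_tV_l=P_l(\partial_tV_{l-1}+F_{l-1})+O(k^{-3}).
$$
Comparing the second formula with \eqref{level}, we get $\sigma_l=\partial_tV_l+F_l+O(lk^{-3})$ for $l<n$. Therefore $\partial_tV_n=P_n\sigma+O(nk^{-3})$. By \eqref{par} and \eqref{sig},
$$
\partial_tV_n=\sigma+O(\eta^2),\qquad\partial_sV_n=P_n\cdots P_1\,\partial_sV_0+O(\theta\lambda^2).
$$

The function $V_n-V_0$ is supported in $Q_n$. Let $r'=k^{-3}w_n$ and $V=V_0+(V_n-V_0)*\varphi_{r'}$. Then $\nabla V=\nabla V_n*\varphi_{r'}+O(k^{-6})$ and $\Lip\nabla V\le Ck^9/r$. Using \eqref{sig} again,
\begin{equation}\label{V}
\partial_tV=\sigma+O(\eta^2),\qquad\partial_sV=(P_n\cdots P_1\,\partial_sV_0)*\varphi_{r'}+O(\theta\lambda^2).
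\end{equation}

\medskip
\emph{Step 4: conclusion.} Put $\widetilde\Xi=\Psi^{-1}\circ\Xi$ and $\widetilde\Phi=(\lambda s,V/\lambda)\circ\widetilde\Xi$. This coincides with $\Phi$ off $\Xi^{-1}([-3R,3R]^2)\subset D(0,5R)$. Property (d) follows from \eqref{X} and the bound on $\Lip\nabla V$.

Mark with a tilde the entries of $D\widetilde\Phi$, and evaluate the derivatives of $X$ and $V$ at $\widetilde\Xi(x)$. We have
$$
1+\tilde\alpha=\frac{1+\alpha}{\partial_sX},\quad\tilde\beta=\frac{\beta-\partial_tX}{\partial_sX},\quad\tilde\gamma=\frac{(1+\tilde\alpha)\,\partial_sV}{\lambda^2},\quad J\widetilde\Phi=(1+\tilde\alpha)\,\partial_tV .
$$
By \eqref{V}, $J\widetilde\Phi=(1+\alpha)\,\sigma_0\circ\Xi+O(\eta^2)$, which is (a). Also
$$
\tilde\alpha=\alpha+O(\theta^2),\qquad\tilde\beta=\beta+O(\theta),\qquad\tilde\gamma=O(\Theta),
$$
and hence $\tilde\nu=O(\Theta^2)$. This gives (b), and shows that \eqref{comp} applies to $D\widetilde\Phi$.

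It remains to prove (c). We need only consider $x,y\in D(0,6R)$ with $|x-y|\le h$. The operator $P_l$ is an average of compositions with the maps $(s,t)\mapsto(s+w_l\chi_lg,t)$, which are $(1+Ck^{-5})$-Lipschitz and move points by at most $w_l$. So \eqref{V} shows that, up to $O(\theta)$, the function $\tilde\gamma$ is an average of functions $\gamma\circ T$, where each $T$ is $2$-Lipschitz and moves points by at most $R$. By \eqref{comp},
$$
|\tilde\gamma(x)-\tilde\gamma(y)|\le C\,\Omega_\Phi(2h)+C\theta .
$$
The same bound holds for $|\tilde\beta(x)-\tilde\beta(y)|$ and for $\Theta^{-1}|\tilde\alpha(x)-\tilde\alpha(y)|$. A second application of \eqref{comp} yields (c).
\end{proof}

\section{$\Phi$ is bilipschitz}
For a bounded function $g$ set $g_r=g*\varphi_r$ and $Y_r=g*(x\varphi_r(x)/r)$. Then $\partial_rg_r=-\dv Y_r$. The kernel defining $Y_r$ has integral zero. So, if $\omega$ is the modulus of continuity of $g$,
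\begin{equation}\label{Y}
|Y_r|\le\omega(r),\qquad|\nabla Y_r|+|\nabla g_r|\le C\omega(r)/r .
\end{equation}

\begin{lemma}\label{dini}
Let $g:\R^2\to[\frac12,2]$ be equal to $1$ off $D(0,d)$, and assume that $I=\int_0^{2d}\omega(r)\,dr/r<\infty$. Then $g$ is the Jacobian of a homeomorphism of the plane with bilipschitz constant at most $e^{CI}$.
\end{lemma}

\begin{proof}
We have $|g-1|\le\omega(d)\le CI$. Hence, for $r\ge2d$, \eqref{Y} holds with $\omega(r)$ replaced by $CId^2/r^2$. The vector field $v_r=Y_r/g_r$ therefore satisfies $\int_0^\infty\Lip v_r\,dr\le CI$ and $\int_0^\infty\|v_r\|_\infty\,dr<\infty$. Since $\partial_rg_r+\dv(g_rv_r)=0$, its flow from $r_1$ to $r_2$ carries $g_{r_1}dx$ to $g_{r_2}dx$, and it is $e^{CI}$-bilipschitz. Let $r_1\to0$ and $r_2\to\infty$.
\end{proof}

A density on $Q$ with values in $[1,2]$ and modulus $\omega$ extends to the plane with the same bounds, with modulus $C(\omega(r)+r)$, and equal to $1$ off $D(0,3)$. So the lemma proves the first assertion of Theorem \ref{T3}. It also proves Theorem \ref{T1}(a) for $N$ in a bounded range.

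\begin{proof}[Proof of Theorem \ref{T1}(a)]
Let $k=\log N$ be large and extend $\rho$ as above. Put $r_j=k^{2-2000j}$, and let $m$ be the first index with $Nr_m\le k^{-2}$. Then $m\le Ck/\ell$, so that
$$
(m+1)\Theta^2\le C\ell^{-1/2},\qquad(m+1)\eta^2\le Ck^{-1}\ell^{-5}.
$$
We construct $\Phi_0,\dots,\Phi_m$ such that, for an absolute constant $C_1$,
\begin{equation}\label{ind}
\begin{gathered}
|J\Phi_j-\rho_{r_j}|\le C_1(j+1)\eta^2,\qquad\big|\log(|D\Phi_j|/\Lambda)\big|\le C_1(j+1)\Theta^2,\\
\Omega_{\Phi_j}(k^{12}r_j)\le C_1\theta,\qquad\Lip D\Phi_j\le k^{1441}/r_j .
\end{gathered}
\end{equation}
Since $\rho_{r_0}=1+O(k^{-4})$, we may take $\Phi_0=\operatorname{diag}(\Lambda,1/\Lambda)$.

Assume that $\Phi_j$ is given, and let $w=r_j$ and $R=k^{12}w$. With $Y_r$ associated with $\rho$, the compactly supported field $E=\int_{r_{j+1}}^{r_j}Y_r\,dr$ satisfies
$$
\dv E=\rho_{r_{j+1}}-\rho_{r_j},\qquad|E|\le w,\qquad|\nabla E|\le C\ell .
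$$
Take a smooth partition of unity $\zeta_p$, $p\in\Z^2$, with $\zeta_p\ge0$ supported in $D(Rp,R)$ and $|\nabla^i\zeta_p|\le CR^{-i}$ for $i=1,2$. The functions $f_p=\dv(\zeta_pE)$ satisfy
$$
f_p=\zeta_p(\rho_{r_{j+1}}-\rho_{r_j})+O(k^{-12}),\qquad\Lip f_p\le C/r_{j+1}.
$$

Split $\Z^2$ into its $144$ classes modulo $12$, numbered $i=0,\dots,143$. We add the $f_p$ to the Jacobian one class at a time, using Lemma \ref{disc} with $r=k^{-1-10i}r_{j+1}$ for the $i$-th class. Within a class, the discs $D(Rp,5R)$ are at distance at least $2R$ from each other. So the modifications can be made simultaneously, and (a)--(d) hold for the result. Call $\Phi_{j+1}$ the last mapping obtained.

We must check the hypotheses of the lemma at each stage. By (a), the Jacobian stays within $o(1)$ of a convex combination of $\rho_{r_j}$ and $\rho_{r_{j+1}}$. By (b), the norm of the differential stays $(1+o(1))\Lambda$. By (d), the Lipschitz constant of the differential is at most $1/r$. By (c), every mapping $\Phi'$ obtained along the way satisfies
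$$
\Omega_{\Phi'}(h)\le C_2\big(\Omega_{\Phi_j}(h)+\theta\big),\qquad h\le R,
$$
where $C_2$ does not depend on $C_1$. Taking $h=R$ gives $\Omega_{\Phi'}(10R)\le10C_2(C_1+1)\theta\le\Theta$, as required.

Now take $h=k^{12}r_{j+1}$. Then $\Omega_{\Phi_j}(h)\le C\Theta^{-1}h\Lip D\Phi_j\le\theta$, and so $\Omega_{\Phi_{j+1}}(h)\le2C_2\theta$. The other three estimates in \eqref{ind} follow from (a), (b) and (d). This closes the induction if $C_1$ is large enough.

The mapping $\Phi_m$ satisfies
$$
|J\Phi_m-\rho|\le C/k,\qquad|D\Phi_m|\le2\Lambda,\qquad\Lip D\Phi_m\le e^{Ck},
$$
and it equals $\Phi_0$ off $D(0,k^{15})$. It is a proper local diffeomorphism of the plane, hence a diffeomorphism, and it is $C\Lambda$-bilipschitz. The function $g=(\rho/J\Phi_m)\circ\Phi_m^{-1}$ equals $1$ off $D(0,k^{16})$, and its modulus of continuity is at most $\min(C/k,\,e^{Ck}r)$. So $I\le C$ in Lemma \ref{dini}, and $g=J\Gamma$ for a $C$-bilipschitz homeomorphism $\Gamma$. We take $\Phi=\Gamma\circ\Phi_m$.
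\end{proof}

\section{Bounded measurable densities}
In this section we prove Theorem \ref{T2}(a). The axes stay fixed, and constants may depend on $A$. Extend $\rho$ by $1$ and set $M_0(s,t)=\int_0^s\rho(s',t)\,ds'$.

For $l\ge1$ let $w_l=2^{-l}$ and $\eta_l=\delta_l=c\,l^{-4/3}$, with $c$ small. Fix a compactly supported $\chi$, equal to $1$ on $[-10,10]^2$, with derivatives so small that it is admissible in the Main Lemma for all $l$. We can then take $Y=C2^l$. Inductively, let $Z_l$ be the function that the Main Lemma associates with $M_{l-1}$, and set
$$
\Psi_l=(s+Z_l,t),\qquad M_l=M_{l-1}\circ\Psi_l .
$$
Since $\sum\eta_l$ is small, each $M_l$ is $2A$-Lipschitz in $s$. The compositions $\Psi_1\circ\dots\circ\Psi_l$ converge uniformly to a bilipschitz mapping $\Psi=(X,t)$ with $\frac12\le\partial_sX\le2$ and $|X-s|\le1$. The density $\sigma=\partial_s(M_0\circ\Psi)$ lies between $1/(2A)$ and $2A$, and $\Psi$ carries $\sigma\,ds\,dt$ to $\rho\,dx$.

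Let $W_l=\int_0^tM_l$ and $W=\lim W_l=\int_0^tM_0\circ\Psi$. By \eqref{bal}, for $|s|\le10$ and $0\le t\le1$,
$$
W_l=\kappa_{w_l}*W_{l-1}+B_l,\qquad|B_l|\le Cl^5w_l^2 .
$$
The probability density $\kappa^{(l)}=\kappa_{w_l}*\kappa_{w_{l+1}}*\cdots$ is supported in $[-2w_l,2w_l]$. Its derivatives of orders $i=1,2$ have $L^1$ norm at most $Cw_l^{-i}$. Iterating the last identity gives
$$
W=\kappa^{(1)}*W_0+\sum_{l\ge1}\kappa^{(l+1)}*B_l,\qquad|s|\le9 .
$$
Hence $V=\partial_sW$ exists everywhere on $[-2,2]\times[0,1]$, and for $|s-s'|=r\le1$,
$$
|V(s,t)-V(s',t)|\le Cr+C\sum_ll^5\min(r,w_l)\le Cr\log^6(3/r).
$$

On the other hand, $V(s,t)=\int_0^t\sigma(s,\tau)\,d\tau$ for almost all $s$. By continuity, $V(s,\cdot)$ is increasing and $2A$-bilipschitz for every $s$. It follows that $(s,t)\mapsto(s,V)$ is injective, and that both it and its inverse have modulus of continuity $O(r\log^6(1/r))$. By Fubini's theorem it carries $\sigma\,ds\,dt$ to Lebesgue measure. The mapping $\Phi=(s,V)\circ\Psi^{-1}$ has the required properties. \qed

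\section{A chirp}
The next lemma shows that the bound in the Main Lemma is essentially best possible, in the form that we need.

\begin{lemma}\label{chirp}
There are absolute constants $K\ge1$ and $c_1>0$ with the following property. Let $T\ge2$, $0<a\le1$ and $0<\eta T\log^2T\le c_1a$. Let $U,V$ be Lipschitz functions of $(x,t)\in\mathcal R=[-KT,KT]\times[T,2T]$ such that, with $\langle\cdot\rangle$ the mean over $\mathcal R$,
$$
\partial_xU\le1,\quad\langle1-\partial_xU\rangle\le12\eta,\quad\langle|\partial_tU|\rangle\le25,\quad\langle|\partial_xV|^2\rangle\le c_1^2a^2T .
$$
Then there is a Lipschitz function $\psi$ supported in $\mathcal R$, with $|\psi|\le CT$ and $|\nabla\psi|\le CT(1+\Lip U)$, such that
$$
\iint\psi\,\Big(\frac32+a\cos\frac{xt}T-J(U,V)\Big)\,dx\,dt\ge c\,aT^2 .
$$
\end{lemma}

\begin{proof}
We fix $K$ at the end of Step 2, and from then on constants may depend on it. The constant $c_1$ is chosen last.

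\medskip
\emph{Step 1: level curves.} Choose $x_-\in[-KT,-KT/2]$ and $x_+\in[KT/2,KT]$ such that $U(x_\pm,\cdot)$ has variation at most $100T$. Add a constant to $U$ so that $Z(t)=x_--U(x_-,t)$ vanishes at $t=T$. Set
$$
m(t)=\int_{x_-}^{x_+}(1-\partial_xU)\,dx=x_+-Z(t)-U(x_+,t)\ge0 .
$$
Then $\int m\le24K\eta T^2$. Thus $m\le T$ somewhere, and so $m\le201T$ everywhere. If $K$ is large, it follows that $U(x_-,t)<-KT/4$ and $U(x_+,t)>KT/4$ for all $t$.

For $s\in I_0=[-KT/4,KT/4]$ let $X(s,t)$ be the first $x\ge x_-$ with $U(x,t)=s$. Then
$$
X(s,t)=s+Z(t)+Y(s,t),\qquad Y(s,t)=\int_{x_-}^{X(s,t)}(1-\partial_xU)\,dx .
$$
So $Y$ is nondecreasing in $s$ and $0\le Y\le m(t)$.

Fix $t$, and let $\mathcal G$ be the set of $x\in[x_-,x_+]$ at which $U$ exceeds all its previous values. The function $1-\mathbf 1_{\mathcal G}\,\partial_xU$ is nonnegative, with integral at most $m(t)$. Changing variables on $\mathcal G$, we obtain, for bounded $H(x,s)$ vanishing for $s\notin I_0$,
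\begin{equation}\label{cv}
\Big|\int_{x_-}^{x_+}H(x,U)\,dx-\int_{I_0}H(X,s)\,ds\Big|\le\|H\|_\infty\,m(t).
\end{equation}

\medskip
\emph{Step 2: the test function.} Fix a nonzero $\chi_0\in C_c^\infty(1,2)$ with $0\le\chi_0\le1$. Set
$$
\chi(t)=\chi_0(t/T),\qquad g(t)=\chi(t)e^{iZ(t)t/T},\qquad\hat g(s)=\int g(t)e^{ist/T}dt .
$$
The function $D_0=\operatorname{Re}\hat g$ has the primitive
$$
D_1(s)=\int\chi(t)\,\frac Tt\,\sin\frac{(s+Z(t))t}T\,dt .
$$
Both $D_0$ and $D_1$ are bounded by $T$. Their frequencies lie in $\pm[1,2]$, and by Plancherel's theorem $\|D_0\|_2^2=\pi T\int\chi^2\simeq T^2$ and $\|D_1\|_2\le CT$.

Since $|g|\le1$ and $\int|g'|\le CT$, we have $\int|g(t+h)-g(t)|^2dt\le ChT$ for $h>0$. Therefore $\int|\hat g(s)|^2|e^{ish/T}-1|^2ds\le ChT^2$. Averaging over $0<h<16/K$ gives
$$
\int_{|s|\ge KT/8}D_0^2\le CT^2/K .
$$
Take a smooth $\zeta:\R\to[0,1]$, supported in $[-\frac14,\frac14]$ and equal to $1$ on $[-\frac18,\frac18]$. Put $G(s)=\zeta(s/KT)D_1(s)$. The above constants do not depend on $K$, so we can fix $K$ so large that
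\begin{equation}\label{main}
\int G'D_0\ge\|D_0\|_2^2-CT^2/K\ge cT^2 .
\end{equation}
The functions $G,G',G''$ are bounded by $CT$, and $\|G\|_2+\|G'\|_2\le CT$. Define $\psi=\chi(t)\,G'(U)$ for $x_-\le x\le x_+$, and $\psi=0$ elsewhere. It satisfies the stated bounds.

\medskip
\emph{Step 3: the Jacobian.} The function $\chi\,G(U)$ vanishes on the boundary of $[x_-,x_+]\times[T,2T]$. Integrating by parts on this rectangle,
$$
\iint\psi\,J(U,V)=\iint\chi'(t)\,G(U)\,\partial_xV .
$$
By \eqref{cv}, $\iint G(U)^2\le CT^3+C\eta T^4\le CT^3$. Hence
\begin{equation}\label{Jest}
\Big|\iint\psi\,J(U,V)\Big|\le\frac CT\cdot T^{3/2}\cdot c_1aT^{3/2}=Cc_1aT^2 .
\end{equation}

\medskip
\emph{Step 4: the density.} By \eqref{cv} and $\int G'=0$,
\begin{equation}\label{dens}
\iint\psi\,\Big(\frac32+a\cos\frac{xt}T\Big)=a\int G'D_0+a\operatorname{Re}\mathcal E+O(\eta T^3),
\end{equation}
where
$$
\mathcal E=\iint G'(s)\,e^{ist/T}g(t)\,b(s,t)\,ds\,dt,\qquad b=e^{iYt/T}-1 .
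$$
For fixed $t$ we have $|b|\le\min(2,2m(t))$, and the variation of $b$ in $s$ is at most $2m(t)$.

We estimate $\mathcal E$ by a dyadic decomposition, as in the Rademacher--Menshov theorem. Let $b_j$ be obtained by averaging $b$, in the variable $s$, on the $2^j$ dyadic subintervals $I$ of $I_0$, and let $b_{-1}=0$. Then $b_j-b_{j-1}=\sum_I\beta_I(t)\mathbf 1_I(s)$, with
$$
\sum_I|\beta_I(t)|^2\le C\sum_I|\beta_I(t)|\le Cm(t).
$$
By Plancherel's theorem, $\int|\int_IG'e^{ist/T}ds|^2dt\le2\pi T\int_I(G')^2$. By the Cauchy--Schwarz inequality, the contribution of $b_j-b_{j-1}$ to $\mathcal E$ is then at most
$$
C\,T^{1/2}\|G'\|_2\Big(\int m\Big)^{1/2}\le CT^2\sqrt{\eta T}.
$$
We stop at the first $j$ for which $|I|\le1$, so that $j\le C\log T$. Then $\int|b-b_j|\,ds\le Cm(t)$, and $b-b_j$ contributes at most $C\eta T^3$. Altogether $|\mathcal E|\le C\sqrt{c_1}\,T^2$, and also $\eta T^3\le Cc_1aT^2$. For $c_1$ small, the lemma follows from \eqref{main}, \eqref{Jest} and \eqref{dens}.
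\end{proof}

\section{Densities that force large distortion}
Let $a_j\le\frac12$ and $\eta_j\le\eta_*$, $j\ge0$, be positive nonincreasing sequences, where $\eta_*$ is a small absolute constant. Let $T_j\ge2$ satisfy
\begin{equation}\label{cond}
\eta_jT_j\log^2T_j\le c_1a_j .
\end{equation}
We may assume $c_1\le\frac12$, so that $\eta_j\le a_j$ and $T_j\le1/\eta_j$. Put $\ep_j=\eta_j^{10}$. We define generations $\mathcal I_j$ of segments, starting from a single segment of length $1/2$ centred in $Q$. When working within generation $j$ we drop the index.

The model cell is $[-2KT,2KT]\times[T/2,5T/2]$. On it consider the function $\cos(xt/T)$, multiplied by a standard cutoff that equals $1$ on $\mathcal R$ and vanishes near the boundary. Its gradient is bounded by $C$. A \emph{cell} of wavelength $b$ is the image of the model cell under $(x,t)\mapsto(bx,bt/\sqrt\eta)$, followed by a rigid motion.

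Given $I\in\mathcal I_j$, let $R_I$ be a rectangle with axis $I$ and height $H\in[\ep^2|I|/2,\ep^2|I|]$, formed by a row of congruent cells with the $x$ direction parallel to $I$. Let $p_I$ be the transplanted model function on each cell, and $0$ off $R_I$. Let $R_I'$ and $R_I''$ be the neighbourhoods of $R_I$ of radii $H$ and $2H$.

Triangulate the plane by congruent isosceles triangles with base angles $\sqrt\eta$ and with base of length $\ep b$ parallel to $I$. Take the edges of the triangles that meet $R_I$, and remove from each end of each edge a fraction $\ep$ of its length. The resulting segments are the children of $I$ in $\mathcal I_{j+1}$.

Distinct children are at distance at least $c\,\ep^2b\sqrt\eta$ from each other, while $R''_{I'}$ lies within $3\ep^3b$ of the child $I'$. So the sets $R''_{I'}$ are disjoint and contained in $R_I'$. They cover at most a fraction $\ep$ of each cell of $R_I$.

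Let $\zeta_I$ be a standard cutoff, equal to $1$ on $R_I'$ and supported in $R_I''$. Set $\rho_{-1}=3/2$. Let $\rho_j=\rho_{j-1}$ off the sets $R_I''$, $I\in\mathcal I_j$, and
$$
\rho_j=(1-\zeta_I)\rho_{j-1}+\zeta_I\big(\tfrac32+a_jp_I\big)\quad\text{on }R_I'' .
$$
These functions take values in $[1,2]$. All the lengths occurring up to generation $j$ are at least $\prod_{i\le j}\eta_i^C$, and
\begin{equation}\label{rho}
\Lip\rho_j\le\prod_{i\le j}\eta_i^{-C},\qquad|\rho_m-\rho_j|\le2a_j\quad(m\ge j).
\end{equation}
For a mapping $\Phi$, let $\lambda_j$ be the maximum of $|\Phi(y)-\Phi(z)|/|y-z|$ over the segments $[y,z]\in\mathcal I_j$.

\begin{lemma}\label{growth}
Let $\rho$ be $\rho_m$ for some $m\ge j$, or the uniform limit of the $\rho_m$. Let $\Phi$ be $L$-Lipschitz on $Q$, with $J\Phi=\rho$ a.e., and assume that
$$
20L^2\eta_j\le c_1a_j\sqrt{T_j}.
$$
Then $\lambda_{j+1}\ge\eta_j^2$. If $\lambda_j\ge\eta_j^2$, then $\lambda_{j+1}\ge(1+\eta_j)\lambda_j$.
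\end{lemma}

\begin{proof}
The hypothesis implies $L\le1/\eta$. Choose $I\in\mathcal I_j$ at which $\lambda_j$ is attained. Rotate the domain and the image so that $I$, and the increment of $\Phi$ along $I$, point in the direction $e_1$. Let $\widetilde\Phi$ be the piecewise affine interpolant of $\Phi$ on the triangulation attached to $I$. On $R_I$,
$$
|\widetilde\Phi-\Phi|\le2L\ep b,\qquad|D\widetilde\Phi|\le CL/\sqrt\eta,\qquad|\partial_e\widetilde\Phi|\le\lambda_{j+1}+2\ep L ,
$$
where $e$ is any of the three unit vectors with argument $0$ or $\pm\sqrt\eta$.

Let $\psi$ be Lipschitz and supported in a cell $\mathcal C$ of $R_I$. Integration by parts gives
$$
\Big|\int\psi\,(J\widetilde\Phi-J\Phi)\Big|\le C\|\widetilde\Phi-\Phi\|_\infty\int|\nabla\psi|\,(|D\widetilde\Phi|+|D\Phi|).
$$
Moreover, $\rho=\frac32+ap_I$ on $\mathcal C$, except on a set of measure at most $\ep|\mathcal C|$. Hence
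\begin{equation}\label{weak}
\Big|\int\psi\,\big(J\widetilde\Phi-\tfrac32-ap_I\big)\Big|\le C\eta^7|\mathcal C|\,\big(\|\psi\|_\infty+b\|\nabla\psi\|_\infty\big).
\end{equation}
Taking for $\psi$ a standard bump shows that $J\widetilde\Phi\ge\frac12$ somewhere. Thus $(\lambda_{j+1}+2\ep L)\,CL/\sqrt\eta\ge\frac12$, which gives $\lambda_{j+1}\ge\eta^2$.

Now assume that $\lambda_j\ge\eta^2$ and $\lambda_{j+1}<(1+\eta)\lambda_j$. Put $\lambda=(1+2\eta)\lambda_j\le2L$. Then $|\partial_e\widetilde\Phi|\le\lambda$ for the three directions $e$. Along each horizontal segment crossing $R_I$, the increment of $\widetilde\Phi^1$ is at least $(\lambda_j-CL\ep^2)|I|\ge(1-\eta)\lambda_j|I|$. So there is a cell $\mathcal C$ on which the mean of $1-\partial_1\widetilde\Phi^1/\lambda$ is at most $3\eta$.

In the coordinates $(x,t)$ of that cell set
$$
U=\frac{\widetilde\Phi^1}{\lambda b},\qquad V=\frac{\lambda\sqrt\eta\;\widetilde\Phi^2}b .
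$$
Then $J(U,V)=J\widetilde\Phi$, $|\partial_xU|\le1$ and $\langle1-\partial_xU\rangle\le12\eta$. The bounds in the two oblique directions give
$$
|\partial_tU|\le1+2(1-\partial_xU)/\eta .
$$
The bound in the horizontal direction gives
$$
|\partial_xV|^2\le2\lambda^4\eta\,(1-\partial_xU).
$$
Therefore $\langle|\partial_tU|\rangle\le25$, $\Lip U\le C/\eta$ and $\langle|\partial_xV|^2\rangle\le(20L^2\eta)^2\le c_1^2a^2T$.

Lemma \ref{chirp} now provides a function $\psi$ for which the left side of \eqref{weak} is at least $c\,a|\mathcal C|\ge c\,\eta|\mathcal C|$, while the right side is at most $C\eta^5|\mathcal C|$. This is impossible if $\eta_*$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}(b)]
Since $\Lip\Phi\ge1$ in any case, we may assume that $k=\log N$ is large. Let $\ell=\log k$ and take the constant sequences
$$
a=\tfrac12,\qquad\eta=C_3\ell^2/k,\qquad T=c_1/(2\eta\ell^2),
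$$
which satisfy \eqref{cond}. Let $m=\lceil4\eta^{-1}\log(1/\eta)\rceil+1$ and $\rho=\rho_m$. If $C_3$ is large, then $\Lip\rho\le N$ by \eqref{rho}, and all lengths occurring up to generation $m$ are at least $1/N$.

Suppose that $J\Phi=\rho$ and that $L=\Lip\Phi$ satisfies $40L^2\eta\le c_1\sqrt T$. Lemma \ref{growth} gives
$$
L\ge\lambda_m\ge\eta^2(1+\eta)^{m-1}>1/\eta\ge L,
$$
a contradiction. Hence $L^2\ge c\sqrt T/\eta\ge c\,k^{3/2}\ell^{-4}$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{T3}]
With $j_0$ large, take
$$
T_j=2,\qquad a_j=\frac1{(j+j_0)\log(j+j_0)},\qquad\eta_j=\frac{c_1a_j}{\log\log(j+j_0)} .
$$
By \eqref{rho}, the $\rho_j$ converge uniformly to a function $\rho$ whose modulus of continuity satisfies $\omega(r)\le4a_j+e^{Cj\log j}r$ for all large $j$. Choosing the largest $j$ with $e^{Cj\log j}\le r^{-1/2}$ gives $\omega(r)\le C/\log(1/r)$ for small $r$.

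If $\rho$ were the Jacobian of a Lipschitz mapping, Lemma \ref{growth} would apply for all large $j$. Since $\sum\eta_j=\infty$, we would get $\lambda_j\to\infty$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(b)]
Denote by $\rho^N$ the density constructed for Theorem \ref{T1}(b). The equation $J\Phi=\rho^N$ entered that proof only through \eqref{weak}, on cells of wavelength $b\ge1/N$. So, for large $N$, the lower bound on $\Lip\Phi$ persists if we only assume
\begin{equation}\label{approx}
\Big|\int\psi\,(J\Phi-\rho^N)\Big|\le N^{-4}\big(\|\psi\|_\infty+\|\nabla\psi\|_\infty\big)
\end{equation}
for all Lipschitz $\psi$ supported in $Q$.

Take disjoint squares $S_i$ of side $2^{-i}$, $i\ge4$, contained in a compact subset of the interior of $Q$. Let $\log N_i=2^i$. Let $\rho$ be a rescaled copy of $\rho^{N_i}$ on $S_i$, and $1$ elsewhere. Suppose that $\Phi$ is a homeomorphism as in the statement, with $0\le\beta<3/4$. We may assume that it preserves orientation. For small $r$, the mapping $\Phi_r=\Phi*\varphi_r$ is $L_r$-Lipschitz near $\bigcup S_i$, with $L_r=O(\log^\beta(1/r))$, and $|\Phi_r-\Phi|\le CrL_r$.

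Let $q$ be a small square of side $h$ meeting $\bigcup S_i$. The linear homotopy between $\Phi_r$ and $\Phi_{r/2}$ on $\partial q$ sweeps an area at most $CrL_r^2h$, counted with multiplicity. This bounds the $L^1$ distance between $\deg(\Phi_r,q,\cdot)$ and $\deg(\Phi_{r/2},q,\cdot)$. As $r\to0$, the degree tends to the characteristic function of $\Phi(q)$ off the null set $\Phi(\partial q)$. Since $\int_qJ\Phi_r$ is the integral of the degree, summing over dyadic values of $r$ gives
$$
\Big|\int_q(J\Phi_r-\rho)\Big|\le CrL_r^2h .
$$
Approximating $\psi$ by constants on squares of side $\sqrt r$, we get, for $\psi$ supported in $S_i$,
$$
\Big|\int\psi\,(J\Phi_r-\rho)\Big|\le C\sqrt r\,L_r^2\big(\|\psi\|_\infty+\|\nabla\psi\|_\infty\big).
$$
Take $r=N_i^{-10}$ and rescale $S_i$ to $Q$. For large $i$ we obtain a mapping that satisfies \eqref{approx} with $N=N_i$ and has Lipschitz constant $O((\log N_i)^\beta)$. This contradicts the lower bound.
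\end{proof}

\section{Final comments}
We have not tried to optimize the powers of $\log\log N$ in Theorem \ref{T1}. In Theorem \ref{T2} there is a real gap, between the exponents $3/4$ and $6$, and we expect $3/4$ to be the correct one. The proof of Theorem \ref{T1}(a) does not give this, because it starts from a mapping whose distortion $\Lambda$ is chosen in advance, according to the finest scale of the density. For a measurable density, the distortion would have to increase gradually with the depth.

Our mappings have no prescribed boundary values. We do not know whether the exponent $3/4$ survives if $\int_Q\rho=1$ and $\Phi$ is required to be the identity on $\partial Q$. Nor do we know the right exponent in higher dimensions, where a bundle contains more curves and can move in more directions.

Finally, our results concern the worst density of a given regularity. They do not describe which individual densities are Jacobians of bilipschitz mappings. That question, like the corresponding one for Beltrami coefficients discussed in \cite{MOV}, is left open.

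\begin{thebibliography}{MOV}
\bibitem[Ba]{Ba} W. Banaszczyk, \emph{Balancing vectors and Gaussian measures of $n$-dimensional convex bodies}, Random Structures Algorithms 12 (1998), 351--360.
\bibitem[BK1]{BK1} D. Burago and B. Kleiner, \emph{Separated nets in Euclidean space and Jacobians of biLipschitz maps}, Geom. Funct. Anal. 8 (1998), 273--282.
\bibitem[BK2]{BK2} D. Burago and B. Kleiner, \emph{Rectifying separated nets}, Geom. Funct. Anal. 12 (2002), 80--92.
\bibitem[DM]{DM} B. Dacorogna and J. Moser, \emph{On a partial differential equation involving the Jacobian determinant}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 7 (1990), 1--26.
\bibitem[DK]{DK} M. Dymond and V. Kalu\v za, \emph{Highly irregular separated nets}, Israel J. Math. 253 (2023).
\bibitem[DKK]{DKK} M. Dymond, V. Kalu\v za and E. Kopeck\'a, \emph{Mapping $n$ grid points onto a square forces an arbitrarily large Lipschitz constant}, Geom. Funct. Anal. 28 (2018), 589--644.
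\bibitem[GR]{GR} J. T. Gill and S. Rohde, \emph{A note on quasiconformal maps with H\"older-continuous dilatation}, arXiv:1302.3899.
\bibitem[LSV]{LSV} L. Lov\'asz, J. Spencer and K. Vesztergombi, \emph{Discrepancy of set-systems and matrices}, European J. Combin. 7 (1986), 151--160.
\bibitem[MOV]{MOV} J. Mateu, J. Orobitg and J. Verdera, \emph{Extra cancellation of even Calder\'on--Zygmund operators and quasiconformal mappings}, J. Math. Pures Appl. 91 (2009), 402--431; arXiv:0802.1185.
\bibitem[Mc]{Mc} C. T. McMullen, \emph{Lipschitz maps and nets in Euclidean space}, Geom. Funct. Anal. 8 (1998), 304--314.
\bibitem[Mo]{Mo} J. Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. 120 (1965), 286--294.
\bibitem[RY]{RY} T. Rivi\`ere and D. Ye, \emph{Resolutions of the prescribed volume form equation}, NoDEA Nonlinear Differential Equations Appl. 3 (1996), 323--369.
\bibitem[Su]{Su} D. Suragan, \emph{Hardy space functions that are not Jacobians}, arXiv:2612.11999.
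\bibitem[Ta]{Ta} J. Tak\'a\v c, \emph{Failure of Lang's Flat Chain Conjecture and non-regularity of the prescribed Jacobian equation}, arXiv:2506.13718.
\end{thebibliography}

\end{document}
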